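\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\Y}{\mathcal Y}
\newcommand{\En}{\mathcal E}
\newcommand{\bV}{\overline{\mathcal V}}
\DeclareMathOperator{osc}{osc}

\title[Mixing for compressible flow]{Exponential Mixing for the One-Dimensional Compressible Navier--Stokes Equations Forced through a Single Mode}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the barotropic compressible Navier--Stokes equations on an interval, driven by one Brownian motion that acts on the lowest Fourier mode of the velocity. For every viscosity, every noise amplitude and every pressure law $p=\kappa\rho^\gamma$ with $\gamma\ge1$, we prove that there is exactly one invariant measure and that it is exponentially mixing. The system is quasilinear and does not smooth the density. The proof combines exponential moments for a majorant of the density, a pathwise H\"ormander argument, and a coupling that requires no bound on the inverse of the Malliavin matrix.
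\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The statistical theory of turbulence assumes that a viscous fluid, stirred at large scales, forgets its initial condition and settles into a single statistically steady state. The relevant stirring acts on a few modes which do not depend on the viscosity. For white-in-time forces of this kind the assumption has been proved for the two-dimensional incompressible Navier--Stokes equations \cite{HM06,HM08}, for other semilinear parabolic systems \cite{HM11}, and, by Friedlander, Glatt-Holtz and Vicol \cite{FGV}, for a dyadic shell model. For the compressible Navier--Stokes equations we know of no such result, even when many modes are forced.

In this article we study a viscous gas in a closed tube $0<x<1$:
\begin{gather}
\rho_t+(\rho u)_x=0,\qquad
d(\rho u)+(\rho u^2+p)_x\,dt=\nu u_{xx}\,dt+\rho\,\sigma(x)\cdot dW,\label{eq:NS}\\
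p=\kappa\rho^\gamma,\qquad u|_{x=0,1}=0,\qquad \int_0^1\rho\,dx=1.\label{eq:BC}
\end{gather}
Here $\nu,\kappa>0$ and $\gamma\ge1$ are arbitrary, and $W$ is a standard Brownian motion in $\R^m$. The components $\sigma_1,\dots,\sigma_m$ of $\sigma$ are smooth, odd, $2$-periodic functions. The main example is
\begin{equation}\label{eq:one}
m=1,\qquad \sigma(x)=\sigma_*\sin\pi x,\qquad\sigma_*\neq0 .
\end{equation}
We allow all initial data with $\rho\in H^1$, $\rho>0$ and $u\in L^2$, and we prove the following.

\begin{enumerate}
\renewcommand{\labelenumi}{(\Roman{enumi})}
\item In Theorem~\ref{thm:exist} we show that \emph{an invariant measure exists for every $\gamma\ge1$}. Coti Zelati, Glatt-Holtz and Trivisa \cite{CGT} proved this for $\gamma=1$ and left the case $\gamma>1$ open.
\item Theorem~\ref{thm:main} is the main result. Under a bracket condition, which holds for \eqref{eq:one}, \emph{the invariant measure $\mu$ is unique and exponentially mixing}. In particular, for every initial state and every bounded observable $f$ that is Lipschitz in the metric of Section~\ref{sec:setting},
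\[
\Big|\E f(\rho(t),u(t))-\int f\,d\mu\Big|\le C(f,\rho_0,u_0)\,e^{-ct}.
\]
This proves the uniqueness conjecture of \cite{CGT} for these forces, and extends it to all $\gamma\ge1$.
\item In Theorem~\ref{thm:diss} we deduce that \emph{the mean dissipation rate exists and does not depend on the initial state}. Almost surely,
\[
\lim_{T\to\infty}\frac\nu T\int_0^T\!\!\int_0^1u_x^2\,dx\,dt=\frac12\int\!\!\int_0^1\rho|\sigma|^2\,dx\,d\mu>0 .
\]
\end{enumerate}
There is no smallness assumption on the Reynolds number, the Mach number or the data. The constants depend on $\nu$, and we do not study the limit $\nu\to0$. We also do not decide uniqueness when the bracket condition fails, as it does for $\sigma=\sin2\pi x$.

Section~\ref{sec:phys} reviews earlier work and describes the method. Section~\ref{sec:setting} sets up the equations in mass coordinates. Section~\ref{sec:mom} proves the moment bounds and (I). Section~\ref{sec:erg} states the main theorem and analyzes the linearized flow, and Section~\ref{sec:diss} proves (III). The coupling argument that completes (II) is in Appendix~\ref{sec:app}.

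\section{Physical Motivation}\label{sec:phys}

\subsection{Statistically steady states}
In \cite[Section 2.3]{FGV} Kolmogorov's 1941 theory is reduced to three assertions. First, at each viscosity all solutions approach one statistically steady state. Second, its dissipation rate stays positive as $\nu\to0$. Third, these states converge to dissipative stationary solutions of the inviscid equations. The first assertion is the ergodic hypothesis, and it is what makes the averages in the other two unambiguous. In \cite{FGV} it is proved for a shell model with noise on the lowest shell, in the range of parameters where the model is semilinear.

We prove the first assertion, with the same kind of forcing, for a quasilinear Navier--Stokes system. Solutions of \eqref{eq:NS}--\eqref{eq:BC} are the plane-symmetric motions of a three-dimensional barotropic gas between two walls.

\subsection{Randomly forced compressible flow}
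The Burgers equation, the usual model for shock turbulence, has a well developed ergodic theory \cite{EKMS}. That theory rests on comparison and contraction principles which are not available for \eqref{eq:NS}. The results we know for compressible fluids concern existence only. Besides \cite{CGT}, they include stationary weak solutions in three dimensions \cite{BFHM}, stationary solutions of the damped isentropic Euler equations \cite{KTT}, and invariant measures for the Navier--Stokes--Korteweg system \cite{DPS}.

\subsection{Towards unique ergodicity without smoothing}
Three features keep \eqref{eq:NS} outside the theory of \cite{HM06,HM11}.

First, the density is not smoothed. In mass coordinates, however, the linearized flow is a compact operator plus multiplication by $\exp(-\gamma\int p\,dt)$. We estimate this factor with the representation formula of Kazhikhov and Shelukhin \cite{KSh}. For bounded noise, asymptotic compactness was used in place of smoothing in \cite{LWXZZ}.

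Second, the relative energy method \cite{Daf}, applied to \eqref{eq:NS} in \cite{CGT}, leads us to a rate of separation that contains $\|p\|_\infty$. The natural tool for bounding this quantity is the effective velocity of Kanel' \cite{Kan}, but its dissipation degenerates near vacuum. We apply Kanel's estimate instead to a majorant of the density which is kept away from vacuum.

Third, we obtain only small fractional moments of the linearized flow, which is too little for the gradient estimates of \cite{HM06}. We therefore use only the qualitative fact that the derivative of the solution with respect to the noise has dense range. It is proved by a quadratic variation argument in the spirit of \cite{MP}. Dense range was used to prove mixing for bounded noise in \cite{Sh,KNS}. Here we combine it with a partition of unity on Wiener space and the Cameron--Martin formula. The last step is a version of the weak Harris theorem \cite{HMS}.

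\section{Mathematical Setting and Preliminaries}\label{sec:setting}

\subsection{Functional Setting}
Replacing $t$ by $\nu t$ and $u$ by $u/\nu$ turns $(\nu,\kappa,\sigma)$ into $(1,\nu^{-2}\kappa,\nu^{-3/2}\sigma)$. From now on $\nu=1$. Constants $C,c>0$ depend only on $\kappa,\gamma,\sigma$ unless we say otherwise.

Let $y=\int_0^x\rho$ be the mass coordinate and $x=X(t,y)$ its inverse. Put $v=1/\rho=X_y$ and $\ell=\log v$. Then \eqref{eq:NS} becomes
\begin{equation}\label{eq:Lag}
v_t=u_y,\qquad du=F_y\,dt+\sigma(X)\cdot dW,\qquad F=\frac{u_y}v-p,\qquad p=\kappa v^{-\gamma}.
\end{equation}
Integrals without limits are over $0<y<1$. We write $\|\cdot\|$ for the $L^2$ norm and $I[g](y)=\int_0^yg$.

The state is $U=(\ell,u)$. Since $\int e^\ell=1$, the function $\ell$ is determined by its class modulo constants. With $E^0=C[0,1]$ and $E^1=H^1(0,1)$, we use the Banach spaces
\[
\X^k=(E^k/\R)\times L^2,\qquad |U|_0=\osc\ell+\|u\|,\qquad |U|_1=\|\ell_y\|+\|u\|.
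\]
We always take the representative with $\int e^\ell=1$. The difference of two such representatives vanishes somewhere, so its sup norm is at most its oscillation. The phase space is $\X^1$. Distances are measured in the weaker norm:
\[
d(U,U')=\min\{1,|U-U'|_0\}.
\]

The pressure potential $Q(\rho)=\kappa+\kappa\rho\int_1^\rho z^{\gamma-2}dz$ satisfies
\begin{equation}\label{eq:Q}
\rho Q'-Q=p-\kappa,\qquad c(1+p)\le Q\le C(1+\rho p),\qquad Q'\ge\kappa\ \text{ for }\rho\ge1 .
\end{equation}
The energy and the dissipation are
\[
\En=\tfrac12\|u\|^2+\int vQ(\rho),\qquad D=\int\frac{u_y^2}v=\int_0^1u_x^2\,dx .
\]
Note that $\|u\|_\infty^2\le D$.

\subsection{Existence and Uniqueness of Solutions}
Introduce potentials $\Theta$ and $\Lambda$ with $\Theta_y=u$ and $\Theta-\Lambda=\ell$. With $\Sigma=I[\sigma(X)]$, the system \eqref{eq:Lag} reads
\begin{equation}\label{eq:pot}
d\Theta=F\,dt+\Sigma\cdot dW,\qquad d\Lambda=-p\,dt+\Sigma\cdot dW .
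\end{equation}
Since $\Sigma_t=I[\sigma'(X)u]$, the functions $A=\Theta-\Sigma\cdot W$ and $B=\Lambda-\Sigma\cdot W$ solve
\begin{equation}\label{eq:AB}
A_t=e^{-\ell}A_{yy}+\sigma'(X)\cdot W-p-\Xi,\qquad B_t=-p-\Xi,\qquad A_y|_{y=0,1}=0,
\end{equation}
where
\[
\ell=A-B,\qquad X=I[e^\ell],\qquad u=A_y+\sigma(X)\cdot W,\qquad \Xi=W\cdot I[\sigma'(X)u].
\]
The data are $A(0)=I[u_0]$ and $B(0)=A(0)-\ell_0$. The condition $X(t,1)=1$ is preserved, because $X_t=\sigma(X)\cdot W$ at $y=1$.

System \eqref{eq:AB} makes sense for every $W$ in $\Omega_T=\{W\in C([0,T];\R^m):W(0)=0\}$. We solve it in
\[
\mathcal U^k=\big(H^1(0,T;L^2)\cap L^2(0,T;H^2_N)\big)\times H^1(0,T;E^k),
\]
where $N$ denotes the Neumann condition. Right-hand sides lie in $\mathcal F^k=L^2(0,T;L^2\times E^k)$. The state at time $t$ is denoted by $U_t=\Phi_t(U,W)$.

\begin{proposition}\label{prop:wp}
Let $T>0$ and $k\in\{0,1\}$.
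\begin{itemize}
\item[(i)] For each $(U,W)\in\X^k\times\Omega_T$ there is a unique solution in $\mathcal U^k$. It is a $C^1$ function of $(U,W)$. The map $\Phi_T:\X^k\times\Omega_T\to\X^k$ and its derivative are bounded on bounded sets.
\item[(ii)] If $U\in\X^1$ and $s>0$, then $A_y\in H^1(s,T;L^2)\cap L^2(s,T;H^2)$. The norm $\|u(T)\|_{H^1}$ is bounded on bounded subsets of $\X^1\times\Omega_T$.
\item[(iii)] As $t\to\infty$, $\Phi_t(U,0)\to0$ in $\X^1$, uniformly on bounded subsets of $\X^1$.
\end{itemize}
\end{proposition}

\begin{proof}
In this proof constants may depend on $T$ and on the norms of $U$ and $W$.

\emph{Local existence.} Let $a(t,y)$ be bounded above and below by positive constants. Multiplication by $\theta_{yy}$ and the method of continuity show that $\theta_t-a\theta_{yy}=G\in L^2_{t,y}$, $\theta(0)\in H^1$, has a unique solution in $H^1(L^2)\cap L^2(H^2_N)\subset C(H^1)$. Freeze $e^{-\ell}$ and the lower order terms in \eqref{eq:AB}. For elements of $\mathcal U^k$ on $[0,\tau]$ that vanish at $t=0$, the sup norm is at most $C\tau^{1/4}$ times the $\mathcal U^k$ norm. Hence the resulting map is a contraction for a $\tau$ that depends only on the norms of the data.

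\emph{Global bounds.} We have
\[
\frac d{dt}\Big(\tfrac12\|A_y\|^2+\int vQ(\rho)\Big)=-D+\int(u_y-pv-A_yu)\,\sigma'(X)\cdot W .
\]
Since $\int|u_y|\le\sqrt D$, Gronwall's lemma bounds $\sup_t\En$ and $\int_0^TD\,dt$. Let
\[
\Psi=\int_0^tF\,ds=A-A(0)+\int_0^t\Xi\,ds .
\]
Then $\|\Psi_y\|$ is bounded, and so is $\frac d{dt}\int\Psi v=-\int pv-\int\Psi_yu$. Thus $\Psi$ is bounded in $H^1$. From $\ell_t=F+p$ we get $(v^\gamma)_t=\gamma Fv^\gamma+\gamma\kappa$, that is,
\begin{equation}\label{eq:Kaz}
v^\gamma(t)=v^\gamma(0)\,e^{\gamma\Psi(t)}+\gamma\kappa\int_0^te^{\gamma(\Psi(t)-\Psi(s))}\,ds .
\end{equation}
So $v$ is bounded in $E^k$ and bounded below. The solution is therefore global and bounded in $\mathcal U^k$.

\emph{Differentiability.} The terms of \eqref{eq:AB} define a smooth map $\mathcal U^k\times\Omega_T\to\mathcal F^k$. A variation $(\theta,\lambda)$ of $(A,B)$ changes $\ell$, $X$, $u$ and $\Xi$ by
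\begin{equation}\label{eq:var}
\begin{gathered}
\phi=\theta-\lambda,\qquad\xi=I[v\phi],\qquad\eta=\theta_y+\xi\,\sigma'(X)\cdot W,\\
\delta\Xi=W\cdot I[\sigma''(X)\xi u+\sigma'(X)\eta].
\end{gathered}
\end{equation}
The linearized system is
\begin{equation}\label{eq:lin}
\begin{aligned}
\theta_t&=v^{-1}\theta_{yy}+G_1,&G_1&=(\gamma p-v^{-1}A_{yy})\phi+\xi\,\sigma''(X)\cdot W-\delta\Xi,\\
\lambda_t&=-\gamma p\lambda+G_2,&G_2&=\gamma p\theta-\delta\Xi .
\end{aligned}
\end{equation}
With $N(t)=\|\theta\|_{H^1}+\|\lambda\|_\infty$ we have
\begin{equation}\label{eq:G}
|G_1|\le C(1+|A_{yy}|)N,\qquad\|G_2\|_{E^k}\le CN .
\end{equation}
Since $\|A_{yy}\|^2$ is integrable in time, Gronwall's lemma shows that \eqref{eq:lin} is well posed in $\mathcal U^k$, for data in $H^1\times E^k$ and any additional force in $\mathcal F^k$. The same estimate for differences gives uniqueness for \eqref{eq:AB}. The implicit function theorem now gives (i).

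(ii) The function $z=A_y$ solves $z_t=(z_y/v)_y+G$ with Dirichlet conditions. Here $G$ is bounded in $L^\infty(L^2)$ and $\ell$ is bounded in $L^\infty(H^1)$. Multiply by $-tz_{yy}$, in a Galerkin approximation, and use
\[
\|\ell_yz_y\|\le C\|z_y\|^{1/2}\|z_{yy}\|^{1/2}.
\]
This bounds $t^{1/2}z$ in $L^\infty(H^1)\cap L^2(H^2)$, and (ii) follows.

(iii) Let $W=0$. Then $(u-\ell_y)_t=-p_y$, so
\[
\mathcal H=\En+\tfrac12\|u-\ell_y\|^2+\int vQ(\rho)-2\kappa
\qquad\text{satisfies}\qquad
\frac{d\mathcal H}{dt}=-D-\gamma\int p\,\ell_y^2 .
\]
The function $v\mapsto vQ(1/v)$ is convex, with minimum $\kappa$ at $v=1$. Hence $\mathcal H\ge c|U|_1^2$, and the solution stays in a bounded subset of $\X^1$. On that set $\mathcal H\le C|U|_1^2\le C(D+\int p\ell_y^2)$. So $\mathcal H$ decays exponentially.
\end{proof}

When $W$ is a Brownian motion, $U_t$ is adapted and solves \eqref{eq:Lag} in the It\^o sense. By uniqueness it is a Markov process. Its semigroup $P_tf(U)=\E f(U_t)$ is Feller on both $\X^0$ and $\X^1$. It\^o's formula gives
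\begin{equation}\label{eq:energy}
d\En=\big(-D+\tfrac12\|\sigma(X)\|^2\big)dt+\Big(\int u\,\sigma(X)\Big)\cdot dW .
\end{equation}

\section{Exponential Moment Bounds and Invariant Measures}\label{sec:mom}

For $U\in\X^0$ and $r\in H^1$ with $r\ge\log\rho$, put
\[
\K(U,r)=\En(U)+\tfrac12\|u+r_y\|^2+\int vQ(e^r),\qquad\K(U)=\inf_r\K(U,r).
\]
For an admissible $r$ we have $\|r_y\|\le C\K(U,r)^{1/2}$ and $e^{\min r}\le C\K(U,r)$. Hence
\begin{equation}\label{eq:Kctrl}
\|u\|+\log\|\rho\|_\infty\le C\sqrt{\K(U)} .
\end{equation}
Taking $r$ constant shows that $\K$ is bounded on bounded subsets of $\X^0$. Replacing a near minimizer $r$ by $r+\|\ell-\ell'\|_\infty$ shows that it is Lipschitz on such sets. We also set
\[
\Y(U)=\|v^\gamma\|_{H^1}\in[1,\infty],\qquad S_t=\sup_y\exp\Big(-\gamma\int_0^tp(s,y)\,ds\Big)\le1 .
\]
Throughout, $U_t$ and $U'_t$ denote solutions driven by the same noise.

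\begin{proposition}\label{prop:mom}
There is $a_0>0$ such that for $0<a\le a_0$, $\varepsilon>0$, $t\ge0$ and $U\in\X^1$,
\begin{align}
\E e^{a\K(U_t)}&\le C\exp\big(ae^{-ct}\K(U)\big),\label{eq:m1}\\
\E\exp\Big(a\int_0^t(D+\|p\|_\infty)\,ds\Big)&\le\exp\big(Ca(\K(U)+t)\big),\label{eq:m2}\\
\E\,\Y(U_t)^a&\le C_\varepsilon e^{\varepsilon\K(U)}\big(e^{-cat}\Y(U)^a+1\big),\label{eq:m3}\\
\E S_t^a&\le C_\varepsilon e^{\varepsilon\K(U)}e^{-cat}\Y(U)^a .\label{eq:m4}
\end{align}
Moreover, for $U,U'\in\X^1$ there is a random variable $K_t$ with
\begin{equation}\label{eq:m5}
d(U_t,U'_t)\le K_t\,d(U,U'),\qquad\E K_t^a\le C\exp\big(Ca(\K(U)+t)\big).
\end{equation}
\end{proposition}

\subsection{A majorant of the density}
We prove \eqref{eq:m1} and \eqref{eq:m2}. Fix a smooth function $g\ge0$ with $-1\le g'\le0$, such that $g'=-1$ on $(-\infty,0]$ and $g=0$ on $[1,\infty)$. Given an admissible $r_0$, solve the ordinary differential equation
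\[
z_t=p-pe^{\gamma z}+g(z-\ell),\qquad z(0)=r_0+\ell_0\ge0 .
\]
The solution is global, stays nonnegative, and lies in $H^1$. So $r=z-\ell$ is admissible at all times. Put $\tilde\rho=e^r$ and $\tilde p=\kappa\tilde\rho^\gamma\ge p$. Since $u+r_y=(\Lambda+z)_y$, \eqref{eq:pot} gives
\[
d(u+r_y)=-(\tilde p-g(r))_y\,dt+\sigma(X)\cdot dW,\qquad r_t=-\frac{u_y}v+p-\tilde p+g(r).
\]
The drift of $\frac12\|u+r_y\|^2$ is therefore
\[
-\int(\gamma\tilde p+|g'(r)|)\,r_y^2+\int\tilde p\,u_y+\int g'(r)r_yu+\tfrac12\|\sigma(X)\|^2 .
\]
By \eqref{eq:Q},
\begin{align*}
\frac d{dt}\int vQ(\tilde\rho)&=-\int\tilde p\,u_y-\int v\tilde\rho\,Q'(\tilde\rho)\big(\tilde p-p-g(r)\big)\\
&\le-\int\tilde p\,u_y+C-\kappa\int v\tilde\rho\,(\tilde p-p).
\end{align*}
Indeed, where $r\ge1$ we have $g=0$ and $Q'\ge\kappa$. Where $r\le1$, the quantities $\tilde\rho$, $\tilde p$ and $\tilde\rho|Q'(\tilde\rho)|(1+g(r))$ are bounded.

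We add these two relations to \eqref{eq:energy}. The terms $\int\tilde pu_y$ cancel, and $\int g'r_yu\le\frac12\int|g'|r_y^2+\frac12D$. Thus $\tilde\K=\K(U_t,r(t))$ satisfies
\[
d\tilde\K\le(C-c\mathcal D)\,dt+\Gamma\cdot dW,\qquad
\mathcal D=D+\int(1+\tilde p)r_y^2+\int v\tilde\rho\,(\tilde p-p),
\]
where $\Gamma=\int(2u+r_y)\sigma(X)$. In particular $|\Gamma|^2\le C\mathcal D$.

We claim that
\begin{equation}\label{eq:coerc}
\|\tilde p\|_\infty+\tilde\K\le C(1+\mathcal D).
\end{equation}
The set $\{\rho\le2\}$ carries at least half of the measure $v\,dy$. If $\min\tilde\rho\ge4$, then $\tilde p-p\ge\tilde p/2$ on that set, and so $\min\tilde p\le\mathcal D$. Also $\osc\sqrt{\tilde p}\le C(\int\tilde pr_y^2)^{1/2}$. This bounds $\|\tilde p\|_\infty$. Next, distinguishing the cases $\tilde\rho\le2\rho$ and $\tilde\rho>2\rho$ gives
\[
v\tilde\rho\,\tilde p\le2\tilde p+2v\tilde\rho\,(\tilde p-p).
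\]
By \eqref{eq:Q} this bounds $\int vQ(\tilde\rho)$, while $\int vQ(\rho)\le C(1+\|p\|_\infty)$. The other terms of $\tilde\K$ are at most $C\mathcal D$. This proves \eqref{eq:coerc}.

Consequently, for some $c_1>0$,
\[
d\tilde\K\le\big(C-c_1(\tilde\K+D+\|p\|_\infty+|\Gamma|^2)\big)dt+\Gamma\cdot dW .
\]
Recall that $\E\exp(M_t-\frac12\langle M\rangle_t)\le1$ for a continuous local martingale with $M_0=0$. For $a\le2c_1$, apply this to the martingale parts of $s\mapsto ae^{-c_1(t-s)}\tilde\K(s)$ and of $a\tilde\K$. We obtain
\[
\E e^{a\tilde\K(t)}\le Ce^{ae^{-c_1t}\tilde\K(0)},\qquad
\E\exp\Big(ac_1\int_0^t(D+\|p\|_\infty)\,ds\Big)\le e^{a\tilde\K(0)+Cat}.
\]
Since $\K(U_t)\le\tilde\K(t)$, taking the infimum over $r_0$ proves \eqref{eq:m1} and \eqref{eq:m2}.

\subsection{Recovery from vacuum}
We prove \eqref{eq:m3} and \eqref{eq:m4}. Let $\Pi=\|u\|^2+\int pv$. Jensen's inequality gives $\Pi\ge\kappa$. By \eqref{eq:pot},
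\[
d\int\Theta v=-\Pi\,dt+\Big(\int\Sigma v\Big)\cdot dW .
\]
Put $M=\Theta-\int\Theta v$ and $n(t)=\int_0^t(\Sigma-\int\Sigma v)\cdot dW$. Then $\|M\|_{H^1}\le2\|u\|$, and
\[
\Psi(t)-\Psi(s)=-\int_s^t\Pi\,ds'+M(t)-M(s)-n(t)+n(s).
\]
Since $\|e^G\|_{H^1}\le Ce^{C\|G\|_{H^1}}$, it follows with $c_2=\gamma\kappa/2$ that
\begin{equation}\label{eq:Psi}
\big\|e^{\gamma(\Psi(t)-\Psi(s))}\big\|_{H^1}\le C\exp\big(-c_2(t-s)+C\|u(t)\|+C\|u(s)\|+N_t\big),
\end{equation}
where
\[
N_t=\sup_{s\le t}\big(C\|n(t)-n(s)\|_{H^1}-c_2(t-s)\big).
\]

We use the following consequence of \cite{KS}. If a continuous martingale in a Hilbert space starts at $0$ and has quadratic variation at most $q$, then its norm exceeds $R$ with probability at most $4e^{-R^2/(4q)}$. The $H^1$-valued martingale $n$ has a bounded integrand. Applying the bound on the intervals $[(t-j)_+,t]$ gives, for $R\ge c_2$,
\[
\Prb(N_t>R)\le\sum_{j\ge1}4\exp\Big(-\frac{(R+c_2(j-1))^2}{Cj}\Big)\le Ce^{-cR}.
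\]
So $\sup_t\E e^{3aN_t}\le C$ for small $a$. Also, by \eqref{eq:m1}, for any $C'$ and $\varepsilon$,
\begin{equation}\label{eq:sqrt}
\sup_s\E\exp\big(C'\sqrt{\K(U_s)}\big)\le C(C',\varepsilon)\,e^{\varepsilon\K(U)}.
\end{equation}

Since $H^1$ is an algebra, \eqref{eq:Kaz} and \eqref{eq:Psi} give
\[
\Y(U_t)\le Ce^{C\|u(t)\|}e^{N_t}\Big(e^{-c_2t+C\|u(0)\|}\Y(U)+\int_0^te^{-c_2(t-s)+C\|u(s)\|}ds\Big).
\]
Raise this to a small power $a\le1/3$. Apply H\"older's inequality to the three factors, and Jensen's inequality to the last one. With \eqref{eq:Kctrl} and \eqref{eq:sqrt} this yields \eqref{eq:m3}. Finally, $\ell_t=F+p$ implies
\[
\exp\Big(-\gamma\int_0^tp\,ds\Big)=v^\gamma(0)\,\rho^\gamma(t)\,e^{\gamma\Psi(t)}.
\]
So \eqref{eq:m4} follows in the same way.

\subsection{Separation of solutions}
We prove \eqref{eq:m5}. We may assume $|U-U'|_0<1$. In this subsection primes on the unknowns refer to the second solution, and $\phi=\ell-\ell'$, $\eta=u-u'$, $\lambda=\Lambda-\Lambda'$. We work up to the first time $\tau$ at which $|U_t-U'_t|_0=1$. Before that time $|\phi|\le1$, so $v\simeq v'$ and $\|X-X'\|_\infty\le C\|\phi\|_\infty$.

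The relative energy is
\[
\mathcal R=\tfrac12\|\eta\|^2+\int\!\!\int_v^{v'}\big(p-\kappa z^{-\gamma}\big)dz\,dy\ \simeq\ \|\eta\|^2+\int pv\phi^2 .
\]
By \eqref{eq:Lag} its drift equals
\[
-\int\frac{\eta_y^2}{v'}-\int\eta_yu_y\Big(\frac1v-\frac1{v'}\Big)
-\int\Big(p'-p+\gamma p\,\frac{v'-v}v\Big)u_y+\tfrac12\|\sigma(X)-\sigma(X')\|^2 .
\]
The first two terms together are at most $CD\|\phi\|_\infty^2$. The third is at most
\[
C\int p\phi^2|u_y|\le C\|\phi\|_\infty D^{1/2}\|p\|_\infty^{1/2}\Big(\int pv\phi^2\Big)^{1/2}
\le C(D+\|p\|_\infty)\big(\mathcal R+\|\phi\|_\infty^2\big).
\]

To control $\|\phi\|_\infty$, set
\[
k(t)=\osc\lambda(0)+2\int_0^t\|p-p'\|_\infty\,ds,\qquad
\mathfrak n(t)=\int_0^t\big(\sigma(X)-\sigma(X')\big)\cdot dW .
\]
By \eqref{eq:pot}, $\osc\phi\le\|\eta\|+\osc\lambda\le\|\eta\|+k+\|\mathfrak n\|$. Hence $\mathcal N=\mathcal R+k^2+\|\mathfrak n\|^2$ satisfies
\[
|U_t-U_t'|_0^2\le C\mathcal N(t),\qquad\mathcal N(0)\le C\En(U)\,|U-U'|_0^2 .
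\]
Since $\|p-p'\|_\infty\le C\|p\|_\infty\|\phi\|_\infty$, we conclude that
\[
d\mathcal N\le C(1+D+\|p\|_\infty)\,\mathcal N\,dt+\mathcal N\,G\cdot dW,\qquad|G|\le C .
\]
Put $G=0$ after $\tau$, and
\[
K_t=C\En(U)^{1/2}\exp\Big(C\int_0^t(1+D+\|p\|_\infty)\,ds+\sup_{s\le t}\Big|\int_0^sG\cdot dW\Big|\Big).
\]
Then $|U_{t\wedge\tau}-U'_{t\wedge\tau}|_0\le K_t|U-U'|_0$. This implies the first part of \eqref{eq:m5}, whether or not $\tau\le t$. The second part follows from \eqref{eq:m2}, Doob's inequality and the Cauchy--Schwarz inequality. Proposition~\ref{prop:mom} is proved. \qed

\subsection{The Lyapunov function}
Let $a_1=a_0/16$ and
\[
\V=(e^{\K}\Y)^{a_1}\ge1,\qquad\bV(U,U')=\V(U)\V(U').
\]
By \eqref{eq:Kctrl}, a subset of $\X^1$ is bounded if and only if $\V$ is bounded on it. On such sets $\V$ is uniformly continuous in $|\cdot|_1$. On $\X^0$ it is lower semicontinuous.

\begin{corollary}\label{cor:mom}
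For each $U\in\X^1$ we have $\sup_{t\ge0}\E\V(U_t)^8<\infty$. There are $\alpha,\vartheta\in(0,1)$ with the following properties. Put
\[
\varrho(U,U')=d(U,U')^\alpha\,\bV(U,U').
\]
Then, for $t\ge1$ and with $\bV=\bV(U,U')$,
\begin{align}
\|\bV(U_t,U_t')\|_{L^2(\Prb)}&\le C\big(e^{-ct}+\bV^{\,\vartheta-1}\big)\,\bV,\label{eq:c1}\\
\|\varrho(U_t,U_t')\|_{L^2(\Prb)}&\le C\big(e^{-ct}+e^t\,\bV^{\,\vartheta-1}\big)\,\varrho(U,U'),\label{eq:c2}\\
\|S_t^\alpha\|_{L^2(\Prb)}&\le C(R)\,e^{-ct}\qquad\text{if }\V(U)\le R .\label{eq:c3}
\end{align}
\end{corollary}

\begin{proof}
By \eqref{eq:m1}, \eqref{eq:m3} and the Cauchy--Schwarz inequality,
\[
\|\V(U_t)\|_{L^8(\Prb)}\le C_\varepsilon\exp\big((a_1e^{-ct}+\varepsilon)\K(U)\big)\big(e^{-ct}\Y(U)^{a_1}+1\big).
\]
This gives the first claim. Fix $\varepsilon$ so that $a_1e^{-c}+2\varepsilon=\vartheta a_1$ with $\vartheta<1$. By \eqref{eq:m5},
\[
\|K_t^\alpha\|_{L^8(\Prb)}\le Ce^{C\alpha(\K(U)+t)} .
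\]
Choose $\alpha\le a_0/8$ with $C\alpha\le\min\{\varepsilon,c/2,1\}$. Now use H\"older's inequality and
\[
\big(e^{-ct}\V(U)+\V(U)^\vartheta\big)\big(e^{-ct}\V(U')+\V(U')^\vartheta\big)\le3e^{-ct}\bV+\bV^{\,\vartheta}.
\]
This gives \eqref{eq:c1} and \eqref{eq:c2}. The bound \eqref{eq:c3} is \eqref{eq:m4}.
\end{proof}

\begin{theorem}\label{thm:exist}
For every $\gamma\ge1$ and every smooth, odd, $2$-periodic $\sigma$, there is an invariant probability measure $\mu$ on $\X^1$. It satisfies $\int\V^8d\mu<\infty$, and $u\in H^1_0$ for $\mu$-almost every state.
\end{theorem}

\begin{proof}
Start from $U=0$. By \eqref{eq:energy} and Corollary~\ref{cor:mom}, the time averages of $\E(\V^8+D)$ over $[0,T]$ are bounded for $T\ge1$. Sublevel sets of $\V^8+D$ are bounded in $H^1\times H^1$, hence relatively compact in $\X^0$. The Krylov--Bogolyubov argument gives an invariant measure on $\X^0$. Lower semicontinuity gives $\int\V^8d\mu<\infty$, so $\mu(\X^1)=1$. The last claim follows from invariance and Proposition~\ref{prop:wp}(ii).
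\end{proof}

\section{Unique Ergodicity and Attraction Properties}\label{sec:erg}

\subsection{Summary of the results}
Let $\mathfrak S$ be the smallest linear space of functions that contains $\sigma_1,\dots,\sigma_m$ and is stable under the maps $\psi\mapsto(\sigma_j\psi)'$. Its elements are smooth, odd and $2$-periodic. The bracket condition is
\begin{equation}\tag{H}\label{eq:H}
\{\psi':\psi\in\mathfrak S\}\ \text{ is dense in }\ \Big\{G\in C[0,1]:\int_0^1G\,dx=0\Big\}.
\end{equation}
It holds whenever some $\sigma_j$ is a nonzero multiple of $\sin\pi x$. Indeed,
\[
(\sin\pi x\,\sin k\pi x)'=\tfrac\pi2\big((k+1)\sin(k+1)\pi x-(k-1)\sin(k-1)\pi x\big),
\]
so in that case $\mathfrak S$ contains every $\sin k\pi x$.

For $f:\X^1\to\R$ define
\[
[f]=\sup_{U\ne U'}\frac{|f(U)-f(U')|}{\varrho(U,U')} .
\]
This is finite for every bounded $|\cdot|_0$-Lipschitz function, and also for unbounded observables such as $\En$. If $[f]<\infty$, then $|f-f(0)|\le C[f]\V$.

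\begin{theorem}\label{thm:main}
Let $\gamma\ge1$ and assume \eqref{eq:H}. Then $\mu$ is the only invariant probability measure on $\X^1$. For every $U\in\X^1$ and every $f$ with $[f]<\infty$, the following hold.
\begin{itemize}
\item[(i)] (Mixing) For $t\ge1$,
\[
\Big|\E f(U_t)-\int f\,d\mu\Big|\le Ce^{-ct}\,\V(U)\,[f].
\]
\item[(ii)] (Strong law of large numbers) Almost surely,
\[
\frac1T\int_0^Tf(U_t)\,dt\to\int f\,d\mu\qquad\text{as }T\to\infty .
\]
\end{itemize}
\end{theorem}

The theorem rests on the following estimate, which is proved in Appendix~\ref{sec:app}.

\begin{proposition}\label{prop:gap}
Under \eqref{eq:H}, $[P_tf]\le Ce^{-ct}[f]$ for all $t\ge1$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Integrate the bound
\[
|P_tf(U)-P_tf(U')|\le Ce^{-ct}[f]\,\V(U)\V(U')
\]
against $\mu(dU')$. This gives (i). If $\mu'$ is invariant on $\X^1$ and $f$ is bounded and Lipschitz, then $\int f\,d\mu'=\int P_tf\,d\mu'\to\int f\,d\mu$ by dominated convergence. So $\mu'=\mu$.

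For (ii), assume $\int f\,d\mu=0$. By (i), the Markov property and Corollary~\ref{cor:mom},
\[
|\E f(U_s)f(U_t)|\le C(U,f)\,e^{-c|t-s|}.
\]
Hence the time average has second moment $O(1/T)$, and it tends to $0$ almost surely along $T=j^2$. The quantity $j^{-2}\int_{j^2}^{(j+1)^2}|f(U_t)|\,dt$ has second moment $O(j^{-2})$, so it also tends to $0$ almost surely. This proves (ii).
\end{proof}

The rest of this section proves the two facts about the linearized flow on which Proposition~\ref{prop:gap} depends.

\subsection{Asymptotic compactness of the linearized flow}

\begin{proposition}\label{prop:compact}
Let $U\in\X^1$ and $W\in\Omega_T$. As an operator on $\X^0$,
\[
D_U\Phi_T(U,W)=J_0+J_1,\qquad\|J_0\|\le S_T,\qquad J_1\text{ compact}.
\]
\end{proposition}

\begin{proof}
Take a variation $(\phi_0,\eta_0)$ of norm at most $1$. The normalization of $\ell$ means that $\int v\phi_0=0$ at $t=0$. Solve \eqref{eq:lin} with $\theta(0)=I[\eta_0]$ and $\lambda(0)=\theta(0)-\phi_0$. Then $N(t)$ is bounded.

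Fix $\delta>0$. By \eqref{eq:G}, the part of $G_1$ supported in $t>T-\delta$ contributes to $\|\theta(T)\|_{H^1}$ at most a constant times the $L^2$ norm of $1+|A_{yy}|$ over that strip. This tends to $0$ with $\delta$. The remaining part of $\theta_y$ solves $z_t=(z_y/v)_y$ for $t>T-\delta$. As in Proposition~\ref{prop:wp}(ii), it is bounded in $H^1$ at time $T$. So $(\phi_0,\eta_0)\mapsto\theta(T)\in H^1$ is a norm limit of compact operators, and is compact. By \eqref{eq:var}, the same is true of $(\phi_0,\eta_0)\mapsto\eta(T)\in L^2$.

Let $\chi=\exp(-\gamma\int_0^Tp\,dt)$. By \eqref{eq:lin} and \eqref{eq:G} with $k=1$, the function $\lambda(T)+\chi\phi_0$ is bounded in $H^1$, which embeds compactly in $C[0,1]$. So we may take $J_0(\phi_0,\eta_0)=(\chi\phi_0,0)$. Since $\min\phi_0\le0\le\max\phi_0$ and $0<\chi\le S_T$, we have $\osc(\chi\phi_0)\le S_T\osc\phi_0$.
\end{proof}

\subsection{The H\"ormander Condition}
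Call $W\in\Omega_T$ \emph{typical} if, along the dyadic partitions of $[0,T]$,
\[
\sum_{t_k\le t}\Delta_kW_i\,\Delta_kW_j\to\delta_{ij}t\qquad\text{for all }t,i,j .
\]
Almost every Brownian path is typical. Let $\mathcal C^1_T$ be the space of $C^1$ paths in $\Omega_T$.

\begin{theorem}\label{thm:Hor}
Assume \eqref{eq:H}. If $U\in\X^1$ and $W$ is typical, then $D_W\Phi_T(U,W)\,\mathcal C^1_T$ is dense in $\X^0$.
\end{theorem}

\begin{proof}
Let $L\in(\X^0)^*$ vanish on this subspace. We show that $L=0$. For $\zeta\in H^1\times C[0,1]$, solve \eqref{eq:lin} on $[t,T]$ with data $\zeta$. Let $L_t\zeta$ be the value of $L$ on the resulting pair $(\phi(T),\eta(T))$.

\emph{Step 1: absolute continuity.} Let $\zeta(\cdot)$ belong to $\mathcal U^0$ on an interval $[s,T]$. It solves \eqref{eq:lin} with some additional force $\mathfrak f\in\mathcal F^0$. By linearity,
\[
L_T\zeta(T)-L_t\zeta(t)=\mathcal I(\mathfrak f\,1_{[t,T]})
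\]
for a bounded linear functional $\mathcal I$ on $\mathcal F^0$. For disjoint intervals $I_i$ we have $\sum_i|\mathcal I(\mathfrak f1_{I_i})|\le C\|\mathfrak f1_{\cup I_i}\|_{\mathcal F^0}$. Hence $t\mapsto L_t\zeta(t)$ is absolutely continuous on $[s,T]$. If $\mathfrak f$ is continuous with values in $H^1\times C[0,1]$, Duhamel's formula shows that its derivative is $L_t\mathfrak f(t)$.

\emph{Step 2: two families of vector fields.} For a smooth, odd, $2$-periodic function $\psi$, put
\[
Z_\psi=\big(I[\psi(X)],\ I[\psi(X)]\big),\qquad
Y_\psi=\big(I[\psi'(X)A_y]-\psi'(X),\ I[\psi'(X)A_y]\big).
\]
Both belong to $\mathcal U^0$ on $[s,T]$ for every $s>0$. This follows from Proposition~\ref{prop:wp}(ii), from $X_t=u$, and from $X_y=v\in H^1$. The Neumann condition holds because $\psi$, $\psi''$ and $A_y$ vanish at the endpoints.

For $Z_\psi$, \eqref{eq:var} gives $\phi=\xi=0$ and $\eta=\psi(X)$. So the right-hand side of \eqref{eq:lin} at $Z_\psi$ is
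\[
\big(\psi'(X),0\big)-\sum_jW_j\,Z_{\sigma_j'\psi}.
\]
Here $Z$ is extended to all smooth functions by the same formula. Both components of $\partial_tZ_\psi$ equal $I[\psi'(X)u]$, where $u=A_y+\sigma(X)\cdot W$. Subtracting and using Step 1,
\begin{equation}\label{eq:bracket}
\frac d{dt}L_tZ_\psi=L_tY_\psi+\sum_jW_j(t)\,L_tZ_{(\sigma_j\psi)'} .
\end{equation}

\emph{Step 3: induction.} Let $h\in\mathcal C^1_T$. Replacing $W$ by $W+\varepsilon h$ in \eqref{eq:pot} adds the force $\varepsilon\sum_j\dot h_jZ_{\sigma_j}$ to \eqref{eq:AB}. Therefore
\[
0=L\big(D_W\Phi_T\,h\big)=\int_0^T\sum_j\dot h_j\,L_tZ_{\sigma_j}\,dt\qquad\text{for all }h .
\]
So $L_tZ_{\sigma_j}=0$ on $(0,T]$ for each $j$.

Suppose that $L_tZ_\psi=0$ on $(0,T]$. Then the right-hand side of \eqref{eq:bracket} vanishes. On $[s,T]$ it has the form $b_0+\sum_jb_jW_j$, where $b_0,\dots,b_m$ are continuous and of bounded variation, by Steps 1 and 2. Since $W$ is typical, its quadratic variation is $\int_s^T\sum_{j\ge1}b_j^2\,dt$. Hence $b_1,\dots,b_m$ vanish, and then so does $b_0$. By induction,
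\[
L_tZ_\psi=L_tY_\psi=0\qquad\text{for all }\psi\in\mathfrak S\text{ and }0<t\le T .
\]

\emph{Step 4: conclusion.} Take $t=T$, and note that $X=X(T,\cdot)$ is a $C^1$ diffeomorphism of $[0,1]$. The first identity says that $L(0,\psi(X))=0$ for $\psi\in\mathfrak S$. By \eqref{eq:H} these functions are dense in $L^2$, so $L$ vanishes on $\{0\}\times L^2$. For $Y_\psi$ we have $\phi=-\psi'(X)$, so the second identity now gives $L(\psi'(X),0)=0$. By \eqref{eq:H} these functions are dense in $C[0,1]/\R$. Thus $L=0$.
\end{proof}

\section{The Mean Dissipation Rate}\label{sec:diss}

We state the last result in the original variables.

\begin{theorem}\label{thm:diss}
Let $\nu>0$ and $\gamma\ge1$, and assume \eqref{eq:H}. For every initial state in $\X^1$, almost surely,
\[
\lim_{T\to\infty}\frac\nu T\int_0^T\!\!\int_0^1u_x^2\,dx\,dt
=\nu\int\!\!\int_0^1u_x^2\,dx\,d\mu
=\frac12\int\!\!\int_0^1\rho|\sigma|^2\,dx\,d\mu>0 .
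\]
\end{theorem}

\begin{proof}
By scaling we may take $\nu=1$. Integrate \eqref{eq:energy} over $[0,T]$ and divide by $T$. By Corollary~\ref{cor:mom}, $\sup_t\E\,\En(U_t)^2<\infty$. Hence $\En(U_T)/T\to0$ almost surely along the integers. The stochastic integral has second moment $O(T)$, so it is $o(T)$ almost surely, by Doob's inequality and the Borel--Cantelli lemma.

The observable $\frac12\|\sigma(X)\|^2=\frac12\int_0^1\rho|\sigma|^2dx$ is bounded and Lipschitz, so Theorem~\ref{thm:main}(ii) applies to it. This gives the limit along the integers. Since $\int_0^TD\,dt$ is monotone in $T$, the limit holds along all $T$. The second equality is the expectation of \eqref{eq:energy} for the stationary solution. Positivity holds because $\rho>0$ and $\sigma\not\equiv0$.
\end{proof}

\appendix

\section{Contraction Estimates for the Markov Semigroup}\label{sec:app}

We prove Proposition~\ref{prop:gap}, assuming \eqref{eq:H} throughout.

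\subsection{Steering nearby solutions together}
For $R>0$ let $\mathcal B_R$ be the set of states with $\|\ell_y\|+\|u\|_{H^1}\le R$. It is compact in $\X^0$ and bounded in $\X^1$.

\begin{proposition}\label{prop:steer}
Let $\omega>0$. For all sufficiently large $T$ the following holds. For every $R$ there is $d_0>0$ such that
\[
|P_Tf(U)-P_Tf(U')|\le\omega\,[f]\,\varrho(U,U')
\qquad\text{if }U,U'\in\mathcal B_R\text{ and }d(U,U')\le d_0 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: choice of $T$.} We claim that for all large $T$ and all $U,U'\in\X^1$,
\begin{equation}\label{eq:T}
\E\big[S_T^\alpha\,\bV(U_T,U'_T)\big]\le\frac\omega8\,\bV(U,U').
\end{equation}
If $\bV(U,U')$ exceeds a large constant, this follows from \eqref{eq:c1} and $S_T\le1$. Otherwise it follows from \eqref{eq:c1}, \eqref{eq:c3} and the Cauchy--Schwarz inequality. Fix such a $T$, and let $\tau\in(0,1)$ be a tolerance to be chosen in terms of $T$ and $\omega$.

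\emph{Step 2: finitely many controls.} Fix $U_*\in\mathcal B_R$ and a typical path $W_*$. The image of the unit ball under the operator $J_1$ of Proposition~\ref{prop:compact} is totally bounded. By Theorem~\ref{thm:Hor}, there is therefore a finite set $\mathfrak H\subset\mathcal C^1_T$ with the following property. For each $\zeta$ with $|\zeta|_0=1$ there is $h\in\mathfrak H$ such that
\[
|D_U\Phi_T\,\zeta+D_W\Phi_T\,h|_0\le S_T+\tau/2\qquad\text{at }(U_*,W_*).
\]
Both $D\Phi_T$ and $S_T$ are continuous on $\X^0\times\Omega_T$. So there are balls around $U_*$ in $\X^0$ and around $W_*$ in $\Omega_T$ on which the following holds. If $U\ne U'$ lie in the first ball, $d=|U-U'|_0$, and $h\in\mathfrak H$ is the control for $\zeta=(U'-U)/d$, then
\begin{equation}\label{eq:steer}
|\Phi_T(U',W+d\,h)-\Phi_T(U,W)|_0\le\big(S_T(U,W)+\tau\big)\,d
\end{equation}
for all $W$ in the second ball.

\emph{Step 3: a partition of unity.} Keep $U_*$ fixed, and choose a compact set of typical paths of probability at least $1-\tau$. Cover it by finitely many of the balls from Step 2. Choose Lipschitz functions $\chi_i\ge0$ on $\Omega_T$, $i\ge1$, supported in these balls, whose sum is at most $1$ and equals $1$ on the compact set. Put $\chi_0=1-\sum_{i\ge1}\chi_i$, so that $\E\chi_0\le\tau$.

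For $U,U'$ in a small ball around $U_*$ we obtain deterministic controls $h_i$, taken from a fixed finite set, such that \eqref{eq:steer} holds with $h=h_i$ wherever $\chi_i>0$. Finitely many such balls cover $\mathcal B_R$. If $d_0$ is small, any $U,U'\in\mathcal B_R$ with $d=d(U,U')\le d_0$ lie in one of them. Below, $C_*$ denotes constants that depend on $T$, $R$, $\tau$ and these finitely many choices, but not on $U$, $U'$, $f$ or $d_0$.

\emph{Step 4: the estimate.} Let $[f]=1$ and $U^i=\Phi_T(U',W+d\,h_i)$. Then
\begin{align*}
P_Tf(U)-P_Tf(U')={}&\E\,\chi_0\big(f(U_T)-f(U'_T)\big)+\sum_{i\ge1}\E\,\chi_i\big(f(U_T)-f(U^i)\big)\\
&+\sum_{i\ge1}\E\,\chi_i\big(f(U^i)-f(U'_T)\big).
\end{align*}
By \eqref{eq:c2}, the first term is at most $Ce^T\sqrt\tau\,\varrho(U,U')$ in absolute value.

Where $\chi_i>0$, Proposition~\ref{prop:wp}(i) shows that $|U'_T|_1\le C_*$ and $|U^i-U'_T|_1\le C_*d$. Hence $\V(U^i)\le2\V(U'_T)$ if $d_0$ is small. By \eqref{eq:steer}, \eqref{eq:T} and \eqref{eq:c1}, the second term is at most
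\[
2d^\alpha\,\E\big[(S_T^\alpha+\tau^\alpha)\bV(U_T,U'_T)\big]\le\Big(\frac\omega4+C\tau^\alpha\Big)\varrho(U,U').
\]

For the third term put $G(W)=f(\Phi_T(U',W))-f(0)$ and $h=d\,h_i$. The Cameron--Martin formula gives
\[
\E\,\chi_i(W)\big(G(W+h)-G(W)\big)=\E\,G(W)\big(\chi_i(W-h)\,\mathcal Z_h-\chi_i(W)\big),
\]
where $\mathcal Z_h=\exp(\int_0^T\dot h\cdot dW-\frac12\int_0^T|\dot h|^2dt)$. The integrand on the right is supported in a bounded set of paths, on which $|G|\le C_*$. Also $\chi_i$ is Lipschitz and $\E|\mathcal Z_h-1|\le C_*d$. So the third term is at most
\[
C_*d\le C_*d_0^{1-\alpha}\varrho(U,U').
\]
Choosing first $\tau$ and then $d_0$ small completes the proof.
\end{proof}

\subsection{Contraction near the diagonal}

\begin{proposition}\label{prop:near}
There are $T_1\ge1$, $d_1\in(0,1)$ and $C_1$ such that, for all $U,U'\in\X^1$,
\begin{align}
|P_{T_1}f(U)-P_{T_1}f(U')|&\le\tfrac12[f]\,\varrho(U,U')&&\text{if }d(U,U')\le d_1,\label{eq:near}\\
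\E\,\bV(U_t,U'_t)&\le\tfrac12\bV(U,U')+C_1&&\text{if }t\ge T_1 .\label{eq:drift}
\end{align}
\end{proposition}

\begin{proof}
By \eqref{eq:c2} there is $C_2$ with $\|\varrho(U_1,U_1')\|_{L^2(\Prb)}\le C_2\varrho(U,U')$. Put $\omega=1/(4C_2)$. Take $T$ so large that Proposition~\ref{prop:steer} applies, and that $Ce^{-cT}\le1/4$ for the constants in \eqref{eq:c1} and \eqref{eq:c2}. Let $T_1=T+1$. Then \eqref{eq:drift} follows from \eqref{eq:c1} and Young's inequality. By \eqref{eq:c2}, there is $R_1$ such that \eqref{eq:near} holds whenever $\bV(U,U')\ge R_1$.

Now let $\bV(U,U')\le R_1$, and consider the event $\mathcal G=\{\sup_{t\le1}|W|\le R_2\}$. By Proposition~\ref{prop:wp}, on $\mathcal G$ both $U_1$ and $U'_1$ lie in a set $\mathcal B_R$, and $|U_1-U'_1|_0\le C_3|U-U'|_0$. Here $R$ and $C_3$ depend only on $R_1$ and $R_2$. For small $d_1$ we may thus apply Proposition~\ref{prop:steer} to $(U_1,U'_1)$ on $\mathcal G$. On the complement we use $[P_Tf]\le Ce^T[f]$, which follows from \eqref{eq:c2}. The Markov property gives
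\[
|P_{T_1}f(U)-P_{T_1}f(U')|\le C_2\big(\omega+Ce^T\,\Prb(\mathcal G^c)^{1/2}\big)[f]\,\varrho(U,U').
\]
Choosing $R_2$ large, and then $d_1$ small, proves \eqref{eq:near}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:gap}}
Put $\delta=d_1^\alpha/2$. For $\beta\in(0,1]$ to be chosen, let
\[
\varrho_\beta=\min\{\varrho/\delta,\ 1+\beta\bV\},\qquad\text{so that}\qquad\beta\varrho\le\varrho_\beta\le\varrho/\delta .
\]
Let $[f]_\beta$ be the corresponding seminorm. Call a pair $(U,U')$ \emph{near} if $\varrho_\beta=\varrho/\delta$, and \emph{far} otherwise. A near pair has $d^\alpha\le2\delta$, that is, $d\le d_1$. Since $[f]\le[f]_\beta/\delta$, \eqref{eq:near} gives
\begin{equation}\label{eq:near2}
|P_{T_1}f(U)-P_{T_1}f(U')|\le\tfrac12[f]_\beta\,\varrho_\beta(U,U')\qquad\text{for near pairs.}
\end{equation}
For far pairs, \eqref{eq:drift} gives $\E\varrho_\beta(U_{T_1},U'_{T_1})\le(1+\beta C_1)\varrho_\beta(U,U')$. Hence
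\begin{equation}\label{eq:nonexp}
[P_{T_1}f]_\beta\le(1+\beta C_1)[f]_\beta .
\end{equation}

The states with $\V\le4C_1$ form a bounded subset of $\X^1$. By Proposition~\ref{prop:wp}(iii), with $W=0$ they all enter any given neighborhood of $0$ in $\X^1$ by some time $T_2=nT_1$. By Proposition~\ref{prop:wp}(i), the same is true when $\sup_{t\le T_2}|W|$ is small, and this event has positive probability. So there are an integer $n$ and a number $q>0$, both independent of $\beta$, such that
\[
\Prb\big(\varrho(U_{T_2},U'_{T_2})\le\delta/2\big)\ge q\qquad\text{whenever }\bV(U,U')\le4C_1 .
\]
Choose $\beta$ so that $(1+\beta C_1)^{n-1}\le3/2$ and $3\beta C_1\le q/4$. Let $[f]_\beta=1$. We bound $|P_{T_2}f(U)-P_{T_2}f(U')|$ in three cases.
\begin{itemize}
\item For a near pair, apply \eqref{eq:near2} to $P_{(n-1)T_1}f$ and use \eqref{eq:nonexp}. The bound is $\frac34\varrho_\beta(U,U')$.
\item For a far pair with $\bV\le4C_1$, \eqref{eq:drift} gives the bound
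\[
\E\varrho_\beta(U_{T_2},U'_{T_2})\le1-\tfrac q2+3\beta C_1\le\big(1-\tfrac q4\big)\varrho_\beta(U,U').
\]
\item For a far pair with $\bV>4C_1$, \eqref{eq:drift} gives the bound
\[
1+\tfrac34\beta\bV\le\frac{1+3\beta C_1}{1+4\beta C_1}\,\varrho_\beta(U,U').
\]
\end{itemize}
Thus $P_{T_2}$ is a strict contraction for $[\,\cdot\,]_\beta$, which is equivalent to $[\,\cdot\,]$. Any $t\ge1$ can be written as $jT_2+s$ with $1\le s\le1+T_2$, and $[P_sf]\le C[f]$ by \eqref{eq:c2}. This proves Proposition~\ref{prop:gap}. \qed

\end{document}
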